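# The five-dimensional AGT correspondence for gauge groups of types D and E

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple group of type $D$ or $E$. We construct a Whittaker vector for the deformed $W$-algebra of $G$, attached to the trivalent node of the Dynkin diagram. We prove that its norm is the $K$-theoretic Nekrasov partition function of pure $G$ gauge theory, to all instanton orders. With the known results in type $A$, this establishes the pure five-dimensional AGT relation for all simply-laced groups. We also prove a Kac determinant formula for these $W$-algebras and a Zamolodchikov recursion for the characters of instanton moduli spaces.

## 1. Introduction

### 1.1 Previous results

The basic case of the five-dimensional AGT correspondence says that the norm of a Whittaker vector of a deformed $W$-algebra is the character of the ring of functions on an instanton moduli space. Awata and Yamada [AY] conjectured this for $SL_2$, and Yanagida [Y] proved it. Awata, Fujino and Ohkubo [AFO] studied its crystal limit $q\to0$. Taki [T] formulated the $SL_N$ case. The correspondence in type $A$, including matter, was established by Neguț [Ng] and by Fukuda, Ohkubo and Shiraishi [FOS].

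In four dimensions the pure correspondence was proved in type $A$ in [SV, MO], and in all simply-laced types by Braverman, Finkelberg and Nakajima [BFN1]. The latter proof uses intersection cohomology, so it does not carry over to $K$-theory.

Keller and Song [KS] raised the five-dimensional question for general $G$. To my knowledge it has remained open outside type $A$, with difficulties on both sides.

* The known all-order expressions for the partition function come from blowup equations [KS] or Coulomb branches [CFHM]. For general $G$ their identification with the geometric character is conjectural.
* The Kac determinant of Bouwknegt and Pilch [BP2] rests on conjectural properties of the generators of the Frenkel–Reshetikhin algebra [FR]. The recent explicit construction of generators in [As] covers only the minuscule nodes in types $D$ and $E$.

### 1.2 Definitions

Let $G$ be simply connected of type $D_r$ ($r\ge4$), $E_6$, $E_7$ or $E_8$. We use the standard notation $T,W,\Phi,Q,\alpha_i,\omega_i,\rho,\theta$, with $(\alpha,\alpha)=2$ for roots. We write $h$ for the Coxeter number and $i\sim j$ for adjacent nodes. **The trivalent node is denoted by $k$.** By inspection, $h$ is even, $w_0\omega_k=-\omega_k$, and
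$$(\omega_k,\rho)>(\omega_j,\rho)\qquad(j\neq k).\tag{1}$$
The value of a weight $\lambda$ at $a\in T$ is $a^\lambda$. For $t\in\mathbb C^*$ and $\beta\in Q$, the element $t^\beta\in T$ is defined by $(t^\beta)^\lambda=t^{(\beta,\lambda)}$.

Let $q_1,q_2$ be algebraically independent complex numbers of modulus less than $1$. Put $p=q_1q_2=\kappa^2$. Our main identities are between rational functions over $\mathbb Q$, so this choice loses nothing. In [AFO] the parameters are $(q_1,q_2)=(q,t^{-1})$.

**The gauge theory.** Let $\mathrm{Bun}^d$ be the moduli space of $G$-bundles on $\mathbb P^2$ of instanton number $d$, trivialized along the line at infinity. Put
$$R_d=\Gamma(\mathrm{Bun}^d,\mathcal O),\qquad Z_d(a)=\operatorname{ch}R_d .$$
The character is taken for $T\times(\mathbb C^*)^2$, and the coordinates on $\mathbb A^2$ have weights $q_1,q_2$. The ring $R_d$ is the coordinate ring of the normalized Uhlenbeck space [BFG]. The function $Z_d$ is rational, $W$-invariant and symmetric in $q_1,q_2$. The Nekrasov partition function is $\sum_d Z_d\Lambda^d$.

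**The $W$-algebra.** Let $C(\kappa)$ be the Cartan matrix with its diagonal entries replaced by $\kappa+\kappa^{-1}$. Let $F=\bigoplus_d F_d$ be the Fock space of the Heisenberg algebra
$$[b_{i,n},b_{j,n'}]=-\delta_{n+n',0}\,\frac{(1-q_1^n)(1-q_2^n)}{n\kappa^n}\,\big(C(\kappa^n)^{-1}\big)_{ij},$$
and put $P(d)=\dim F_d$. For $a\in T$ set, as in [FR],
$$Y_i(z)=a^{\omega_i}:\!\exp\sum_{n\ne0}b_{i,n}z^{-n}\!:,\qquad A_i(z)=\;:\!Y_i(\kappa z)Y_i(z/\kappa)\prod_{j\sim i}Y_j(z)^{-1}\!: .$$

Let $\mathfrak M=\mathfrak M_j(v)$ be the Nakajima quiver variety of the Dynkin diagram, with dimension vector $v$ and a one-dimensional framing at $j$. Stability means that the framing generates the representation. Let $V_l$ be the tautological bundles. Let $\mathbb C^*$ act so that each arrow is an equivariant map $V_{\rm source}\to\kappa V_{\rm target}$, with trivial action on the framing. The fixed locus is projective, so the equivariant Euler characteristic $\chi$ is defined by localization.

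The generating currents of the deformed $W$-algebra are the fundamental $qq$-characters of Nekrasov [Ne] and Kimura–Pestun [KP]:
$$T_j(z)=\sum_nT_{j,n}z^{-n}=\sum_v q_1^{-\frac12\dim\mathfrak M}\,\chi\Big(\mathfrak M,\ \wedge_{-q_1}T^*\mathfrak M\otimes:\!Y_j(z)\prod_lA_l(zV_l)^{-1}\!:\Big).\tag{2}$$
Here $A_l(zV_l)$ is the product over the Chern roots of $V_l$. The sum is finite, and the term indexed by $v$ is proportional to $a^{\omega_j-\sum v_l\alpha_l}$. The sum begins
$$T_j(z)=Y_j(z)\,+:\!Y_j(z)A_j(z/\kappa)^{-1}\!:+\cdots,$$
and every further term has $v_j>0$ and $v_l>0$ for some $l\ne j$. We write $F(a)$ for $F$ with these operators.

For $\alpha\in\Phi$ and $m,n\ge1$ put
$$\ell_{\alpha,m,n}=1-q_1^mq_2^na^\alpha,\qquad D_{\alpha,m,n}=\{\ell_{\alpha,m,n}=0\}\subset T .$$
We call $D_{\alpha,m,n}$ a *Kac divisor of level $mn$*.

### 1.3 Results

**Theorem A.** *Suppose $a$ lies on no Kac divisor. There are unique formal sums $|\Psi\rangle=\sum_d|\Psi_d\rangle$ and $\langle\Psi|=\sum_d\langle\Psi_d|$, with components in $F_d$ and $F_d^*$, which begin with the vacuum and satisfy*
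$$T_{j,n}|\Psi\rangle=\delta_{jk}\delta_{n1}|\Psi\rangle,\qquad\langle\Psi|T_{j,-n}=\delta_{jk}\delta_{n1}\langle\Psi|\qquad(n\geq1).\tag{3}$$
*For every $d\geq0$,*
$$\boxed{\ \langle\Psi_d|\Psi_d\rangle=(q_1q_2)^{hd/2}\,Z_d(a).\ }$$

The proof uses two further results. For an $r$-tuple $I$ of partitions, let $X_I$ be the product, in a fixed order, of the modes $T_{j,-n}$ over all $j$ and all parts $n$ of the $j$-th partition. Let $X_I^\dagger$ be the reversed product of the modes $T_{j,n}$. Put $\mathsf G_d=(\langle0|X_I^\dagger X_J|0\rangle)_{|I|=|J|=d}$.

**Theorem B.** *Up to a nonzero constant, $\det\mathsf G_d$ equals*
$$\Delta_d=\prod_{\alpha\in\Phi}\ \prod_{mn\le d}\ell_{\alpha,m,n}^{\,P(d-mn)} .$$
*In particular, the vectors $X_I|0\rangle$ form a basis of $F(a)$ off the Kac divisors.*

**Theorem C.** *The poles of $Z_d$ are simple and lie on Kac divisors of level at most $d$. On $D_{\alpha,m,n}$,*
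$$\ell_{\alpha,m,n}Z_d(a)=\frac{Z_{d-mn}(aq_1^{m\alpha})}{\displaystyle\prod_{\substack{-m<i\le m,\ -n<j\le n\\(i,j)\neq(0,0)}}(1-q_1^iq_2^j)\ \prod_{\substack{\gamma\in\Phi\\(\gamma,\alpha)=1}}\prod_{i=1}^m\prod_{j=1}^n\ell_{\gamma,i,j}}.\tag{4}$$
*For $d\ge1$ and generic $a$, we have $Z_d(at^{2\rho})\to0$ as $t\to0$.*

The crystal limit of [AFO] extends as well.

**Corollary D.** $\displaystyle\lim_{q_1\to0}\,(q_1q_2)^{-hd/2}\langle\Psi_d|\Psi_d\rangle=1/(q_2;q_2)_d$.

Theorem A is an identity of partition functions. We do not construct an action on a $K$-group, and we do not treat matter or non-simply-laced groups.

We compare poles and residues, as was done for $SL_2$ in [FL, Y]; see [SB] for the residue formula for $SL_N$. Sections 2 and 3 treat the $W$-algebra. Sections 4 and 5 prove Theorem C. Section 6 shows that growth estimates force the residues on the two sides to agree, so that no norms of singular vectors have to be computed.

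## 2. Reduction to the deformed Virasoro algebra

Fix a node $i$. The modes of $A_i$ commute with $b_{l,n}$ for $l\neq i$. Hence $F=F'\otimes F''$, where $F'$ is generated by the former and $F''$ by the latter. Choose $u$ with $u^2=a^{\alpha_i}$, and define
$$b_n=\frac{\sum_lC_{il}(\kappa^n)b_{l,n}}{\kappa^n+\kappa^{-n}},\qquad Y(z)=u:\!\exp\sum_{n\neq0} b_nz^{-n}\!:,\qquad\mathsf t(z)=Y(z)\,+:\!Y(z/p)^{-1}\!: .$$
Then $A_i(z)=\,:\!Y(\kappa z)Y(z/\kappa)\!:$, and $\mathsf t(z)$ is the deformed Virasoro current. Call this module $F'_u$. We use two known facts [SKAO, BP1].

**(V1)** If $u^{\pm2}\ne q_1^mq_2^n$ for all $m,n\ge1$, then $F'_u$ is the Verma module of highest weight $u+u^{-1}$ and is irreducible. Thus $F'_u\cong F'_{1/u}$.

**(V2)** If $u^2=q_1^mq_2^n$, then $F'_u$ contains a singular vector of degree $mn$ and highest weight $u'+1/u'$, where $u'=uq_1^{-m}$. By (V1), it gives an injection $F'_{u'}\to F'_u$.

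The anti-automorphism $b_n\mapsto-p^{-n}b_{-n}$ identifies the graded dual of $F'_u$ with $F'_{1/u}$, and exchanges $\mathsf t_n$ with $\mathsf t_{-n}$. Dualizing (V2) gives:

**(V3)** If $u^{-2}=q_1^mq_2^n$, there is a surjection $F'_u\to F'_{uq_1^m}$ of degree $-mn$.

**Lemma 2.1.** *Let $\phi:F'_u\to F'_{u'}$ be a homogeneous map commuting with $\mathsf t(z)$. Then $\phi\otimes1:F(a)\to F(a\,(u'/u)^{\alpha_i})$ commutes with every $T_j(z)$.*

*Proof.* We use Grassmannian fibrations in the manner of [Na]. Fix $v_l$ for $l\ne i$. Let $V'=\mathbb C^{\delta_{ij}}\oplus\bigoplus_{l\sim i}V_l$ and $N=\dim V'$. The vertex operator in (2) is
$$:\!Y(zV')A_i(zV_i)^{-1}\!:\otimes\,\mathcal V(z),$$
where $\mathcal V$ acts on $F''$ and does not involve $V_i$. The only dependence of $\mathcal V$ on $a$ and $u$ is a factor $a^\lambda u^{-N}$, where $\lambda=\omega_j-\sum_{l\ne i}v_l\alpha_l$. Since $(\lambda,\alpha_i)=N$, this factor is the same on the source and the target of $\phi\otimes1$.

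Combine the arrows at $i$ into maps $\varphi:V'\to V_i$ and $\varphi^*:V_i\to V'$. Consider the data consisting of the remaining arrows and an element $X\in\operatorname{End}V'$ of weight $\kappa^2$. Impose no relations, but require that the framing generate $\bigoplus_{l\ne i}V_l$ under these arrows and the blocks of $X$. Let $\mathcal B$ be the quotient of this space by $\prod_{l\ne i}GL(V_l)$. It is a smooth framed quiver moduli space with projective $\mathbb C^*$-fixed locus, and it does not depend on $v_i$.

A representation is stable exactly when $\varphi$ is surjective and the above data, with $X=\varphi^*\varphi$, are stable. The moment map equation at $i$ is $\varphi\varphi^*=0$. So $(\varphi,\varphi^*)$ is a point of $T^*\mathrm{Gr}$, where $\mathrm{Gr}$ parametrizes rank $v_i$ quotients of $V'$.

Let $\mathcal Y\to\mathcal B$ be the flat base change of the proper map $T^*\mathrm{Gr}\to\operatorname{End}V'$. The other moment map equations cut out $\mathfrak M$ in $\mathcal Y$. They form a regular section of a bundle pulled back from $\mathcal B$. The class $T\mathfrak M-T(T^*\mathrm{Gr})$ is also pulled back from $\mathcal B$. Neither depends on $v_i$.

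Push forward to $\mathcal B$ and sum over $v_i$. The resulting part of (2) is
$$\chi\big(\mathcal B,\ \mathcal C\otimes\mathsf t_N(zV')\otimes\mathcal V(z)\big).\tag{5}$$
Here $\mathcal C$ is a localized $K$-class independent of $a$. The factor $\mathsf t_N$ is the sum of the pushforwards from the spaces $T^*\mathrm{Gr}$ to $\operatorname{End}V'$, so its matrix elements are symmetric Laurent polynomials. Localization on $T^*\mathrm{Gr}$ gives
$$\mathsf t_N(x_1,\dots,x_N)=\prod_{s,s'}\Big(1-\frac{x_s}{px_{s'}}\Big)\sum_{I\subset\{1,\dots,N\}}\ \prod_{s\in I,\,s'\notin I}S\Big(\frac{x_{s'}}{x_s}\Big):\!\prod_sY(x_s)\prod_{s\in I}A_i(x_s/\kappa)^{-1}\!:,$$
where
$$S(x)=\frac{(1-q_1x)(1-q_2x)}{(1-x)(1-px)}=S\Big(\frac1{px}\Big).$$
By Wick's theorem, the sum over $I$ is $\prod_{s<s'}f(x_{s'}/x_s)\,\mathsf t(x_1)\cdots\mathsf t(x_N)$, where
$$f(x)=\exp\sum_{n\geq1}\frac{(1-q_1^n)(1-q_2^n)}{n(1+p^n)}x^n.$$
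Thus $\phi$ commutes with $\mathsf t_N$, and $\phi\otimes1$ commutes with (5). ∎

A *word* is a product of modes $T_{j,n}$. Facts (V1)–(V3) and the lemma give the following.

**Proposition 2.2.**

1. *For every word $X$, the function $\langle0|X|0\rangle$ lies in $\mathbb C[T]^W$.*
2. *For $a\in D_{-\alpha_i,m,n}$ there is an injective intertwiner $\iota:F(aq_1^{-m\alpha_i})\to F(a)$ of degree $mn$.*
3. *For $a\in D_{\alpha_i,m,n}$ there is a surjective intertwiner $\pi:F(a)\to F(aq_1^{m\alpha_i})$ of degree $-mn$.*

## 3. The Kac determinant and the Whittaker vector

For a word $X$, let $\omega_X$ be the sum of the weights $\omega_j$ over its letters $T_{j,n}$. Every power $a^\mu$ occurring in $X$ has $\mu\le\omega_X$.

For $f\in\mathbb C[T]$, let $\deg f$ be the largest value of $(\mu,\rho)$ over the weights $\mu$ of $f$. This degree is additive. A $W$-invariant $f$ is constant if $\deg f\le0$, and is zero if $\deg f<0$.

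**Lemma 3.1.** *Take $P(d)$ words $X'_s$ lowering degree by $d$, and $P(d)$ words $X''_{s'}$ raising degree by $d$. Then $\det(\langle0|X'_sX''_{s'}|0\rangle)$ is divisible by $\Delta_d$.*

*Proof.* On $D_{-\alpha_i,m,n}$, each covector $\langle0|X'_s$ kills the image of $\iota$. So the matrix has corank at least $P(d-mn)$ there, and its determinant vanishes to at least that order. By $W$-invariance the same holds for every root. ∎

*Proof of Theorem B.* Replace each $T_j$ by $a^{-\omega_j}Y_j$ in the vectors $X_I|0\rangle$. The resulting vectors form a basis. Indeed, it suffices to check this at $q_1=1$ with $\kappa$ fixed. There the annihilation operators act by zero, and the negative modes of the $Y_j$ are free polynomial generators. The same holds for the covectors.

Counting parts of partitions gives
$$\sum_{|I|=d}\omega_{X_I}=s_d\,\rho,\qquad s_d=\sum_{mn\le d}P(d-mn).$$
Hence $\det\mathsf G_d$ has highest weight $2s_d\rho$, with nonzero coefficient. So does $\Delta_d$. By Lemma 3.1, their ratio is a $W$-invariant Laurent polynomial of degree zero, hence a nonzero constant. ∎

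Let $K$ be the index with $X_K=T_{k,-1}^d$.

**Proposition 3.2.** *Off the Kac divisors, the equations (3) have unique normalized solutions, and*
$$\langle\Psi_d|\Psi_d\rangle=(\mathsf G_d^{-1})_{KK}.$$

*Proof.* The equations force $\langle0|X_I^\dagger|\Psi_d\rangle=\delta_{IK}$. By Theorem B this determines $|\Psi_d\rangle$. Define $|\Psi_d\rangle$ in this way.

Let $X\neq T_{k,1}^d$ be any word in positive modes of total degree $d$. By Cramer's rule, $\langle0|X|\Psi_d\rangle$ is a ratio of determinants. The denominator is $\det\mathsf G_d$, and the numerator is obtained from it by replacing $X_K^\dagger$ with $X$. By Lemma 3.1 the ratio lies in $\mathbb C[T]^W$.

Its degree is at most $(\omega_X-d\omega_k,\rho)$. This is negative by (1), since $X$ has at most $d$ letters. So $\langle0|X|\Psi_d\rangle=0$.

The first equation in (3) therefore holds after pairing with every word in positive modes, and hence it holds. The covector is treated in the same way. The formula for the norm follows from the definitions. ∎

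Put $N_d=\kappa^{-hd}\langle\Psi_d|\Psi_d\rangle$. Up to a constant, $\Delta_dN_d$ is the $(K,K)$ cofactor of $\mathsf G_d$. It is $W$-invariant, and its weights are at most $2s_d\rho-2d\omega_k$. Since $w_0\omega_k=-\omega_k$, every weight $\mu$ of $\Delta_dN_d$ satisfies
$$|(\mu,\xi)|\le(2s_d\rho-2d\omega_k,\ \xi)\qquad\text{for all dominant }\xi.\tag{6}$$
In particular, for $d\ge1$ we have $N_d(at^{2\rho})\to0$ as $t\to0$.

**Proposition 3.3.** *The poles of $N_d$ are simple. On $D=D_{\alpha,m,n}$, with $\ell=\ell_{\alpha,m,n}$,*
$$(\ell N_d)(a)=(\ell N_{mn})(a)\,N_{d-mn}(aq_1^{m\alpha}).$$

*Proof.* By $W$-invariance we may take $\alpha=\alpha_i$. Let $a\in D$ be very general. Then $a'=aq_1^{m\alpha}$ lies on no Kac divisor, because $a'^{\,\alpha}=q_1^mq_2^{-n}$.

Factor $\mathsf G_d=\mathsf L\mathsf R$, where $\mathsf L$ has rows $\langle0|X_I^\dagger$ and $\mathsf R$ has columns $X_J|0\rangle$. On $D$ these columns lie in $\ker\pi$, which has codimension $P(d-mn)$ in $F_d$. This number is the exact order of vanishing of $\det\mathsf G_d$. It follows that:

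* $\mathsf L$ is invertible at $a$, so $|\Psi\rangle$ is regular there;
* the columns of $\mathsf R$ span $\ker\pi$;
* $\mathsf R^{-1}$ has at most a simple pole, by the Smith normal form, and so does $\langle\Psi|$.

The value of $\ell\langle\Psi|$ at $a$ satisfies (3). It kills the columns of $\mathsf R$, because $\langle\Psi|$ takes constant values on them. So it factors through $\pi$. By uniqueness at $a'$, it equals $c_1\langle\Psi(a')|\pi$ for a scalar $c_1$. Similarly, $\pi|\Psi(a)\rangle=c_2|\Psi(a')\rangle$.

Thus $(\ell N_d)(a)$ is $N_{d-mn}(a')$ times a factor independent of $d$. Taking $d=mn$ identifies the factor. ∎

## 4. A formula for the instanton character

In Sections 4 and 5 we write $q=q_1$. Add the affine simple root $\alpha_0=\delta-\theta$, and let $\widehat Q_+$ be the set of $\beta=\sum_{i=0}^r\beta_i\alpha_i$ with integers $\beta_i\geq0$. The element $\delta$ is orthogonal to everything. Extend the notation by setting $a^\delta=q_2$ and $t^\delta=1\in T$. Put
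$$z_i=a^{\alpha_i},\qquad(q)_\beta=\prod_i(q;q)_{\beta_i},\qquad\varepsilon_\beta=q^{(\beta,\beta)/2}a^\beta .$$
Define $J_\beta$ and $K_\beta$ by $J_0=1$ and the fermionic recursion of [FFJMM]:
$$J_\beta=\sum_{0\le\gamma\le\beta}\frac{K_\gamma}{(q)_{\beta-\gamma}},\qquad K_\gamma=\varepsilon_\gamma J_\gamma.\tag{7}$$
Both are zero outside $\widehat Q_+$.

**Proposition 4.1.** *As power series in $\Lambda,q,z_0,\dots,z_r$,*
$$\sum_dZ_d\Lambda^d=\frac{\prod_{\alpha\in\Phi_+}(qa^\alpha;q)_\infty}{(\Lambda;q)_\infty}\sum_{\beta\in\widehat Q_+}K_\beta\Lambda^{\beta_0}.\tag{8}$$

We prove this by realizing $J_\beta$ as a character of functions on a moduli space of parabolic bundles, and then letting the parabolic degree tend to infinity.

### 4.1 Facts used from the literature

Facts (F1)–(F3) are from [BFG], and (F4) is from [BF].

**(F1)** The space $\mathrm{Bun}^d$ is smooth and irreducible. It is open in the affine Uhlenbeck variety $\mathcal U^d$, with complement of codimension at least $2$. It also classifies bundles on $\mathbb P^1\times\mathbb P^1$, with coordinates $(x,x')$, trivialized along $\{x=\infty\}\cup\{x'=\infty\}$.

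The lines $x=\mathrm{const}$ on which a bundle is nontrivial are the roots of a monic polynomial $Q_0(x)$ of degree $d$, with coefficients in $R_d$. Away from these lines the bundle is canonically trivialized. There is a similar polynomial $Q'(x')$ for the other ruling.

**(F2)** Let $\beta=d\delta+\gamma$ with $\gamma\in Q$. Let $M^\beta$ be the space of based maps of degree $\beta$ from $\mathbb P^1$ to the affine Kashiwara flag scheme. It is a smooth irreducible variety. It classifies bundles $\mathcal E\in\mathrm{Bun}^d$ together with a $B$-reduction of degree $\gamma$ on the line $L=\{x'=0\}$, standard at $x=\infty$.

Let $Q_i(x)$ and $S_i(x)$ be the first two Plücker coordinates in the $i$-th fundamental representation, with $Q_i$ monic of degree $\beta_i$. The map $\varpi=(Q_i)_i$ to the affine space $\mathbb A^\beta$ of colored divisors has the factorization property. It is flat: this is Conjecture 2.27 of [BFG], proved there for affine type in §15.

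Let $w_{i,s}$ be the roots of $Q_i$, and let $y_{i,s}=S_i(w_{i,s})$. Where all the $w_{i,s}$ are distinct, these coordinates identify $M^\beta$, up to permutations, with the locus $\{y_{i,s}\ne0\}$. We choose $B\supset T$ so that $w_{i,s}$ has weight $q$ and $y_{i,s}$ has weight $q^{\beta_i}z_i$.

**(F3)** The parabolic Uhlenbeck space contains $M^\beta$, maps to $\mathcal U^d$ and to the space of based quasi-maps, and also has the factorization property [BFG, §§9–10]. For a simple root it adds the divisor $y=0$. Hence, where all the $w_{i,s}$ are distinct, both maps extend across the divisors $y_{i,s}=0$.

**(F4)** The finite zastava space $\mathcal Z^\gamma\supset M^\gamma$ is a normal affine variety. Its coordinate ring is generated by the coefficients of the Plücker vectors. A general point of a boundary divisor is a map of degree $\gamma-\alpha_i$ whose $i$-th Plücker vector has been multiplied by a factor $x-x_0$.

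### 4.2 Parabolic bundles

Let $\mathcal A^+_\beta\subset\mathcal O(M^\beta)$ be the subring of functions that are polynomial in the $y_{i,s}$, with coefficients rational in the $w_{i,s}$.

**Lemma 4.2.** $\operatorname{ch}\mathcal A_\beta^+=J_\beta$.

*Proof.* Let $\mathcal A$ be the Coulomb branch algebra of the unframed affine quiver with dimension vector $\beta$. We recall its structure from [BFN2, §§4–6] and [BFN3, §3]; see also [MW].

The algebra $\mathcal A$ is a subring of $\mathbb C(w)[y^{\pm1}]$, free over $\mathbb C[\mathbb A^\beta]$. It is filtered by the dominant coweights $\lambda=(\lambda_{i,s})$ of $\prod_i GL(\beta_i)$. The piece indexed by $\lambda$ involves only monomials $y^\mu$ with $\mu\leq\lambda$ up to permutation. Taking the $y^\lambda$ term identifies the graded piece with
$$\mathbb C[w]^{\mathrm{Stab}\,\lambda}\cdot y^\lambda\prod_{i,\ s<s'}(w_{i,s}-w_{i,s'})^{-|\lambda_{i,s}-\lambda_{i,s'}|}\prod_{\text{edges }ij}\ \prod_{s,s'}(w_{i,s}-w_{j,s'})^{-\min(\lambda_{i,s},\lambda_{j,s'})}.\tag{9}$$

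We claim that $\mathcal A=\mathcal O(M^\beta)$. This is [BFN3, Theorem 3.22] in a form that does not need the normality hypothesis made there.

First localize at a height one prime of $\mathbb C[\mathbb A^\beta]$. At most two of the $w_{i,s}$ collide there. Factorization on one side, and localization of Coulomb branches on the other, reduce the comparison to the degrees $\alpha_i$, $2\alpha_i$ and $\alpha_i+\alpha_j$. Our affine diagram has no multiple edges, so these are the finite type cases checked in the proof of [BFN3, Theorem 3.1].

Next, both rings are the intersections of these localizations. For $\mathcal A$ this follows from freeness. For $\mathcal O(M^\beta)$ it follows from the smoothness of $M^\beta$ and the flatness of $\varpi$. This proves the claim.

By triangularity, $\mathcal A_\beta^+$ consists of the pieces with all $\lambda_{i,s}\ge0$. For such $\lambda$ put $\beta^{(m)}=\sum_i\#\{s:\lambda_{i,s}\ge m\}\,\alpha_i$. The generator in (9) has $q$-degree
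$$\sum_i\sum_{s,s'}\min(\lambda_{i,s},\lambda_{i,s'})-\sum_{\text{edges }ij}\sum_{s,s'}\min(\lambda_{i,s},\lambda_{j,s'})=\sum_{m\ge1}\tfrac12(\beta^{(m)},\beta^{(m)}).$$
Therefore
$$\operatorname{ch}\mathcal A^+_\beta=\sum_{\beta=\beta^{(0)}\ge\beta^{(1)}\ge\cdots}\ \prod_{m\ge1}\frac{\varepsilon_{\beta^{(m)}}}{(q)_{\beta^{(m-1)}-\beta^{(m)}}},$$
summed over sequences that are eventually zero. This is the solution of (7). ∎

### 4.3 The limit of large parabolic degree

We use jets at infinity, as in [BF, §2]. Let $\mathfrak J$ be the space of formal arcs at $x=\infty$ in $G/[B,B]$ starting at the base point. Let $\mathfrak J_e$ be the affine space of their $e$-jets. Then
$$\operatorname{ch}\mathcal O(\mathfrak J)=(q;q)_\infty^{-r}\prod_{\alpha\in\Phi_+}(qa^\alpha;q)_\infty^{-1}.\tag{10}$$

A point of $M^\beta$ gives a line subbundle in each fundamental bundle associated with $\mathcal E|_L$. Let $v_i(x)$ be a generator of it over $\mathbb A^1$. Normalize it so that, in the canonical trivialization, $x^{-(\omega_i,\gamma)}v_i(x)$ tends to the highest weight vector as $x\to\infty$. These expansions define an equivariant map $\mathsf j:M^\beta\to\mathfrak J$.

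The vector $Q_0^{(\omega_i,\theta)}v_i$ is the top component of the $i$-th affine Plücker vector. So the coordinates of $\mathsf j$ are polynomials in the Plücker coefficients. Elements of $R_d$ are integral over $\mathcal O(\mathcal U^d)$. By (F3), pullback therefore gives a graded homomorphism
$$R_d\otimes\mathcal O(\mathfrak J)\longrightarrow\mathcal A^+_\beta.\tag{11}$$

From now on take $\gamma=2N\rho$ with $N$ large.

**Lemma 4.3.** *Fix $e$ and $\mathcal E\in\mathrm{Bun}^d$. For all large $N$, the map $M^\beta\to\mathrm{Bun}^d\times\mathfrak J_e$ is smooth at some point over $\mathcal E$.*

*Proof.* Let $\mathfrak n=[\mathfrak b,\mathfrak b]$. At a reduction $\mathcal F$, deformations of $(v_i)$ are governed by the bundle $(\mathfrak g/\mathfrak n)_{\mathcal F}$. So the map is smooth at $\mathcal F$ if
$$H^1\big(L,(\mathfrak g/\mathfrak n)_{\mathcal F}(-(e+1)\infty)\big)=0.$$
By Serre duality, this says that no nonzero element of
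$$H=H^0\big(L,\mathfrak g_{\mathcal E}\otimes\Omega_L((e+1)\infty)\big)$$
takes values in $\mathfrak b_{\mathcal F}$.

Take a formal germ of a reduction at $\infty$ whose coordinates in the big cell are algebraically independent over $\mathbb C(x)$. It has this property, because the intersection of all Borel subalgebras is zero. Since $H$ is finite-dimensional, the property holds for all germs whose jet of some order $e'$ lies in a certain dense open set. It remains to find a reduction of degree $\gamma$ with such a jet.

Trivialize $\mathcal E|_L$ away from $x=0$, compatibly with the framing. Reductions then become based maps $\phi:\mathbb P^1\to G/B$. The difference between the degree of the reduction and the degree of $\phi$ depends only on a jet of bounded order at $0$. It therefore equals a constant $\nu$ on a dense open set of such jets.

For large $N$ there are based maps $\phi$ of degree $\gamma-\nu$, and $\phi^*T(G/B)$ is filtered by line bundles of large degree. So evaluation of the jets at $0$ and $\infty$ is smooth, hence dominant. A general $\phi$ gives the required reduction. ∎

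**Lemma 4.4.** *Fix $e$. For all large $N$, the map (11) is an isomorphism in $q$-degrees at most $e$.*

*Proof.* By Lemma 4.3, the map is injective on $R_d\otimes\mathcal O(\mathfrak J_e)$. In particular $R_d$ has nonnegative $q$-degrees, by Lemma 4.2. Injectivity in degrees at most $e$ follows.

Let $U=\{Q'(0)\neq0\}\subset\mathrm{Bun}^d$ be the locus of bundles trivial on $L$. The function $Q'(0)$ has $q$-degree zero, so $\mathcal O(U)$ has nonnegative $q$-degrees. Over $U$ we have $M^\beta|_U=U\times M^\gamma$.

Under this identification, $\mathsf j$ differs from the jet map of $M^\gamma$ by a change of trivialization that depends regularly on the point of $U$. So $\mathsf j$, $Q_i$ and $S_i$ extend to $U\times\mathcal Z^\gamma$. By (F4), the map
$$\mathcal O(U)\otimes\mathcal O(\mathfrak J)\to\mathcal O(U\times\mathcal Z^\gamma)$$
is surjective.

Let $f\in\mathcal A_\beta^+$ be homogeneous of degree at most $e$. Each boundary divisor of $U\times\mathcal Z^\gamma$ dominates $\mathbb A^\beta$, by (F4) and the dominance of $\varpi$ on $M^{\beta-\alpha_i}$. At its general point the $w_{i,s}$ are thus distinct and the $y_{i,s}$ are regular. By normality, $f$ is regular on $U\times\mathcal Z^\gamma$.

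Hence $f$ is the pullback of some $\tilde f\in\mathcal O(U)\otimes\mathcal O(\mathfrak J)$ of the same degree. Since degrees are nonnegative, $\tilde f\in\mathcal O(U\times\mathfrak J_e)$.

Take $N$ so large that Lemma 4.3 applies to one point of each component $\Theta$ of $\mathrm{Bun}^d\setminus U$. A pole of $\tilde f$ along $\Theta\times\mathfrak J_e$ would then pull back to a pole of $f$. So $\tilde f\in R_d\otimes\mathcal O(\mathfrak J_e)$. ∎

*Proof of Proposition 4.1.* By Lemmas 4.2 and 4.4, $Z_d\operatorname{ch}\mathcal O(\mathfrak J)=\lim_NJ_{d\delta+2N\rho}$. By (7), this limit is
$$(q;q)_\infty^{-r}\sum_{\beta_0\le d}\frac{K_\beta}{(q;q)_{d-\beta_0}}.$$
Now use (10) and Euler's identity $\sum_n\Lambda^n/(q;q)_n=1/(\Lambda;q)_\infty$. ∎

## 5. Proof of Theorem C

Put $\Pi(a)=\prod_\gamma(qa^\gamma;q)_\infty$, where $\gamma$ runs over the positive real affine roots. This function is holomorphic on $T$ and has simple zeros along its divisors.

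**Proposition 5.1.** *The functions $\Pi J_\beta$ are holomorphic on $T$. If $\gamma$ is a positive real root, $m\geq1$ and $q^ma^\gamma=1$, then*
$$(\Pi J_\beta)(a)=(\Pi J_{\beta-m\gamma})(aq^{m\gamma}).$$
*The same holds with $K$ in place of $J$.*

*Proof.* **Step 1: possible poles.** For $\beta=n\delta+\mu$ with $\mu\in Q$, we have $\varepsilon_\beta=q_1^{(\mu,\mu)/2}q_2^na^\mu$. For $\beta>0$, the divisor $\{\varepsilon_\beta=1\}$ is empty if $\mu=0$ and is reduced otherwise. Since $q_1,q_2$ are independent, the divisors for different $\beta$ have no common component.

Let $D$ be a component of $\{\varepsilon_\beta=1\}$. By (7), each $J_{\beta'}$ has at most a simple pole along $D$, and has none unless $\beta'\ge\beta$. On $D$ we have $\varepsilon_{\beta'}(a)=\varepsilon_{\beta'-\beta}(aq^\beta)$. Taking residues in (7) and inducting on $\beta'$ gives
$$\big((1-\varepsilon_\beta)J_{\beta'}\big)\big|_D=C_D\,J_{\beta'-\beta}(aq^\beta),\qquad C_D=\big((1-\varepsilon_\beta)J_\beta\big)\big|_D.\tag{12}$$

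**Step 2: a reflection symmetry.** This step is a form of the Bailey lemma and the Bailey lattice. Introduce formal variables $X^\beta=\prod_i X_i^{\beta_i}$. Put $E(X)=1/(X;q)_\infty$, and let $\varepsilon$ be the operator $X^\beta\mapsto\varepsilon_\beta X^\beta$. By (7), $J=\sum J_\beta X^\beta$ is fixed by the operator $\mathcal H=\prod_jE(X_j)\circ\varepsilon$. It is the only fixed series up to a scalar.

Fix $i\in\{0,\dots,r\}$. Define
$$\psi(u;X)=\sum_{n\ge0}\frac{(q^{n+1}u;q)_\infty}{(q;q)_n}X^n,\qquad u_\beta=z_iq^{(\beta,\alpha_i)},\qquad e_\beta=X^\beta\psi(u_\beta;X_i).$$
A limiting case of the $q$-Chu–Vandermonde identity reads
$$\sum_{s=0}^n\frac{q^{s^2}u^s}{(q;q)_{n-s}(q;q)_s(qu;q)_s}=\frac1{(q;q)_n(qu;q)_n}.\tag{13}$$
It gives $E(X_i)\,\varepsilon\,e_\beta=\varepsilon_\beta e_\beta$.

Comparing coefficients shows that $(1-u)\psi(u;X)=\psi(u/q;X)-uX\psi(qu;X)$. Hence, for $j\neq i$,
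$$X_je_\beta=\begin{cases}\dfrac{e_{\beta+\alpha_j}}{1-u_\beta}+\dfrac{e_{\beta+s_i\alpha_j}}{1-u_\beta^{-1}}&\text{if }j\sim i,\\[2mm]e_{\beta+\alpha_j}&\text{otherwise.}\end{cases}$$

Let $\beta$ range over the monoid generated by the $\alpha_j$ and $s_i\alpha_j$ with $j\neq i$. These formulas show that $\mathcal H$ acts triangularly on the corresponding $e_\beta$, with diagonal entries $\varepsilon_\beta$.

Define $s_ia$ by $s_ia=a\,z_i^{-\alpha_i}$. The substitution $(\beta,a)\mapsto(s_i\beta,s_ia)$ preserves $\varepsilon_\beta$ and inverts $u_\beta$. So it preserves the matrix of $\mathcal H$. Uniqueness of the fixed series now gives
$$(qz_i;q)_\infty J=\sum_\beta B_\beta e_\beta,\qquad B_0=1,\qquad B_\beta(a)=B_{s_i\beta}(s_ia),\tag{14}$$
with $B_\beta=0$ outside the monoid.

**Step 3: actual poles.** Let $D$ be a component of $\{\varepsilon_\beta=1\}$, with $\beta\notin\mathbb Z\alpha_i$. At a very general point of $D$ we have $z_i\notin q^{\mathbb Z}$, and $J_{\beta'}$ is regular for all $\beta'<\beta$. By triangularity in (14),
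$$(qz_i;q)_\infty J_\beta-(qu_\beta;q)_\infty B_\beta\quad\text{has no pole along }D.\tag{15}$$
So $C_D\ne0$ implies that $s_i\beta\in\widehat Q_+$ and $C_{s_iD}\neq0$.

Since $(\beta,\beta)>0$, some $s_i$ lowers the height of $\beta$. Repeating this reduces us to $\beta=m\alpha_j$. In that case (13) gives
$$J_{m\alpha_j}=\frac1{(q;q)_m(qz_j;q)_m}.$$
Therefore $C_D\neq0$ only if $\beta=m\gamma$ for a positive real root $\gamma$ and $D=\{q^ma^\gamma=1\}$. With (12), this proves holomorphy.

**Step 4: residues.** For such $\beta$ and $D$, consider the function $(\Pi J_\beta)(a)/\Pi(aq^\beta)$ on $D$. The product $\Pi_i=\Pi/(qz_i;q)_\infty$ is $s_i$-invariant. If $\gamma\ne\alpha_i$, then (15) shows that our function equals
$$(\Pi_iB_\beta)(a)/\Pi_i(aq^\beta).$$
By (14), it is unchanged under $(\beta,a)\mapsto(s_i\beta,s_ia)$.

So we may assume $\gamma=\alpha_j$. Then $aq^\beta=s_ja$ on $D$, and the numerator and denominator both equal $\Pi_j(a)(q^{m+1};q)_\infty$. The function is therefore $1$. The proposition now follows from (12) and the identity for $\varepsilon$ in Step 1. ∎

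**Convergence.** Put $\eta_\beta=\varepsilon_\beta/(1-\varepsilon_\beta)$. For $\beta>0$, (7) says that $K_\beta=\eta_\beta\sum_{\gamma<\beta}K_\gamma/(q)_{\beta-\gamma}$. Iterating gives
$$\sum_{\beta_0\le d}|K_\beta|\le\prod_{\beta>0,\ \beta_0\le d}(1+c|\eta_\beta|),\qquad c=\sup_\gamma|(q)_\gamma|^{-1}.\tag{16}$$
For bounded $\beta_0$, the numbers $\varepsilon_\beta$ decay like a Gaussian. So each coefficient of $\Lambda$ in (8) converges locally uniformly, after finitely many local denominators are cleared. By analytic continuation from the region $|z_i|<1$, (8) holds as an identity of meromorphic functions on $T$.

**Poles and residues.** Put $\Pi^\circ=\prod_{\gamma\in\Phi}\prod_{i,j\ge1}\ell_{\gamma,i,j}$. Then (8) reads
$$\Pi^\circ\sum_dZ_d\Lambda^d=(\Lambda;q)_\infty^{-1}\sum_\beta\Pi K_\beta\Lambda^{\beta_0}.$$
By Proposition 5.1, $\Pi^\circ Z_d$ is holomorphic. Applying that proposition to the root $\alpha+n\delta$ gives, on $D_{\alpha,m,n}$,
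$$(\Pi^\circ Z_d)(a)=(\Pi^\circ Z_{d-mn})(a'),\qquad a'=aq_1^{m\alpha},$$
where the right side is zero if $mn>d$.

To compare the two infinite products, pair each root $\gamma$ having $(\gamma,\alpha)=1$ with the root $\gamma-\alpha$. On $D_{\alpha,m,n}$ this gives
$$\sum_{\gamma\in\Phi}(a^\gamma-a'^{\,\gamma})=(q_1^{-m}-q_1^m)(q_2^{-n}-q_2^n)+(1-q_1^m)(1-q_2^n)\sum_{(\gamma,\alpha)=1}a^\gamma .$$
Multiplying by $\sum_{i,j\ge1}q_1^iq_2^j$ lists the factors of $\Pi^\circ(a)/\Pi^\circ(a')$. They are $\ell_{\alpha,m,n}$ and the factors in the denominator of (4). This proves (4).

**Decay.** Replace a generic $a$ by $at^{2\rho}$ and let $t\to0$. Each $\eta_\beta$ has a finite limit. So the series $J$ and $K=\sum K_\beta X^\beta$ have coefficientwise limits $J^0$ and $K^0$.

Grade $X^\beta$ by $(\beta,\rho)$. Then $X_0$ has negative degree and the other $X_i$ have positive degree. Since $K_\beta=\varepsilon_\beta J_\beta$, the series $J^0$ lies in degrees $\ge0$ and $K^0$ lies in degrees $\le0$. By (7),
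$$\prod_{i\ne0}E(X_i)^{-1}J^0=E(X_0)K^0.$$
Both sides must therefore lie in degree zero. They equal the degree zero part of $J^0$, and also that of $K^0$. In degree zero, $K^0_\beta=\varepsilon_\beta J^0_\beta$ with $\varepsilon_\beta\ne1$ for $\beta\ne0$. So both sides equal $1$, and $K^0=(X_0;q)_\infty$.

For each $d$, only finitely many $\beta$ with $\beta_0\le d$ have degree $\le0$. Thus (16) allows us to pass to the limit in (8), and the limit is $1$. Theorem C is proved. ∎

## 6. Proof of Theorem A

By Proposition 3.2, it remains to prove that $N_d=Z_d$. We need two lemmas.

**Lemma 6.1.** *Let $mn=m'n'=d$ and $\gamma\ne\pm\alpha$. Exclude the case where $(\gamma,\alpha)=1$ and $(m',n')=(m,n)$. Let $\Sigma$ be a component of $D_{\alpha,m,n}\cap D_{\gamma,m',n'}$. Then the restrictions of $\ell_{\alpha,m,n}Z_d$ and $\ell_{\alpha,m,n}N_d$ to $D_{\alpha,m,n}$ have no pole along $\Sigma$.*

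*Proof.* The roots that are constant on $\Sigma$ form the subsystem $\Phi'$ spanned by $\alpha$ and $\gamma$. It has type $A_1\times A_1$ or $A_2$.

If $(\alpha,\gamma)=-1$, the root $\alpha+\gamma$ gives a Kac divisor through $\Sigma$ of level $(m+m')(n+n')>d$. If $(\alpha,\gamma)=1$, the roots $\pm(\alpha-\gamma)$ give none, because $(m-m')(n-n')\le0$. So the two given divisors are the only Kac divisors of level at most $d$ containing $\Sigma$.

For $Z_d$, a factor in the denominator of (4) can then vanish on $\Sigma$ only if $(\gamma,\alpha)=1$, $m'\le m$ and $n'\le n$. This is the excluded case.

Now suppose that the residue of $N_d$ has a pole along $\Sigma$. Near a general point of $\Sigma$, $\det\mathsf G_d$ is a unit times $\ell_{\alpha,m,n}\ell_{\gamma,m',n'}$. So the $(K,K)$ cofactor is nonzero there, and $\ker\mathsf G_d$ is a line.

By Lemma 3.1 and Cramer's rule, the matrix $\tau_j$ of $T_{j,0}$ in the basis $X_I|0\rangle$ has entries in $\mathbb C[T]^W$. Put $\chi_j(a)=\langle0|T_{j,0}|0\rangle$. This function is $W$-invariant with highest term $a^{\omega_j}$. So the $\chi_j$ generate $\mathbb C[T]^W$.

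At a general point of $D_{-\alpha_i,m,n}$, the matrix $\mathsf R$ from the proof of Proposition 3.3 is invertible, because $\mathsf L$ accounts for the simple zero of $\det\mathsf G_d$. The kernel of $\mathsf G_d$ therefore corresponds to the vector $\iota|0\rangle$. By $W$-invariance, at a general point of $D_{\alpha,m,n}$ the kernel is an eigenline of $\tau_j$ with eigenvalue $\chi_j(aq_1^{m\alpha})$. The corresponding statement holds on $D_{\gamma,m',n'}$.

Approaching $\Sigma$ along both divisors gives $\chi_j(aq_1^{m\alpha})=\chi_j(aq_1^{m'\gamma})$ for all $j$. Hence there is $w\in W$ with
$$w(aq_1^{m\alpha})=aq_1^{m'\gamma}\qquad\text{for all }a\in\Sigma.$$
This $w$ fixes $\Phi'^\perp$ pointwise, so it lies in the Weyl group of $\Phi'$.

For $\beta\in\Phi'$ and $a\in\Sigma$, write $a^\beta=q_1^{-(\lambda,\beta)}q_2^{-(\mu,\beta)}$ with $\lambda,\mu\in\mathbb Q\Phi'$. Comparing powers of $q_2$ gives $w\mu=\mu$. But $(\mu,\alpha)=n$ and $(\mu,\gamma)=n'$, so $\mu$ is regular for $\Phi'$ outside the excluded case. Thus $w=1$ and $m\alpha=m'\gamma$, a contradiction. ∎

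Let $\Phi_1=\{\gamma\in\Phi:(\gamma,\alpha_k)=1\}$. It has $2h-4$ elements, since $\sum_\gamma(\gamma,\alpha_k)^2=4h$. The involution $\gamma\mapsto\alpha_k-\gamma$ exchanges its positive and negative elements. Let $\Gamma$ be the sum of its $h-2$ positive elements.

**Lemma 6.2.** $\Gamma=2\omega_k+\frac{h-4}2\alpha_k$.

*Proof.* If $l\neq k$ is not adjacent to $k$, then $s_l$ permutes the summands of $\Gamma$. So $(\Gamma,\alpha_l)=0$.

If $j\ne l$ are both adjacent to $k$, then $\eta=\alpha_j+\alpha_k+\alpha_l$ is a root orthogonal to $\alpha_k$. The reflection $s_\eta$ permutes those summands of $\Gamma$ that are not supported on $\{j,k,l\}$. The remaining summands are $\alpha_k+\alpha_j$ and $\alpha_k+\alpha_l$. So $(\Gamma,\eta)=2=(2\omega_k,\eta)$.

Since $k$ is trivalent, these vectors $\alpha_l$ and $\eta$ span $\alpha_k^\perp$. Hence $\Gamma-2\omega_k$ is a multiple of $\alpha_k$. Pairing with $\alpha_k$ gives the coefficient. ∎

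*Proof that $N_d=Z_d$.* We use induction on $d$, the case $d=0$ being trivial. Put $\mathcal D=N_d-Z_d$.

By Proposition 3.3, Theorem C and the induction hypothesis, the residues of $\mathcal D$ vanish on Kac divisors of level less than $d$. So $\mathcal D$ has at most simple poles, on divisors of level exactly $d$.

Fix $m,n$ with $mn=d$. Put $D=D_{\alpha_k,m,n}$ and $\ell=\ell_{\alpha_k,m,n}$. The residue $(\ell\mathcal D)|_D$ can have poles only where $D$ meets another divisor of level $d$. By Lemma 6.1, the function
$$g=(\ell\mathcal D)|_D\cdot\prod_{\gamma\in\Phi_1}\ell_{\gamma,m,n}$$
is regular on $D$. We show that $g=0$.

The vector $\xi=2\rho-\alpha_k$ is orthogonal to $\alpha_k$ and pairs positively with every other positive root. For general $a\in D$, the curve $at^\xi$ lies in $D$. So $g(at^\xi)$ is a Laurent polynomial in $t$. By Lemma 6.2,
$$M:=(\Gamma,\xi)=(2\omega_k,\xi)>0.$$
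As $t^{\pm1}\to\infty$ along this curve, we have three estimates:

* $\prod_{\gamma\in\Phi_1}\ell_{\gamma,m,n}=O(t^{\pm M})$;
* $\ell Z_d=O(t^{\mp dM})$, by (4);
* $\ell N_d=O(t^{\mp dM})$, by (6), since $\Delta_d/\ell$ grows exactly like $t^{\pm(2s_d\rho,\xi)}$.

Thus $g(at^\xi)=O(t^{\mp(d-1)M})$ at both ends. If $d\ge2$, this forces $g=0$.

If $d=1$, then $g(at^\xi)$ is constant in $t$. It suffices to compare the leading terms of the two residues as $t\to\infty$. In this limit only the terms of (2) with $v$ supported at $k$ contribute to leading order.

For $j\ne k$, the leading term of $\langle0|T_{j,1}$ is $a^{\omega_j}\langle0|b_{j,1}$, and that of $T_{j,-1}|0\rangle$ is $a^{\omega_j}b_{j,-1}|0\rangle$. Modulo the span of these, the leading terms for $j=k$ are
$$a^{\omega_k}(1-pa^{-\alpha_k})\langle0|b_{k,1},\qquad a^{\omega_k}(1-p^{-1}a^{-\alpha_k})\,b_{k,-1}|0\rangle .$$
The inverse of the matrix $([b_{i,1},b_{j,-1}])$ has $(k,k)$ entry $-(1+p)/((1-q_1)(1-q_2))$. So the leading term of $(\mathsf G_1^{-1})_{KK}$ is
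$$\frac{-(1+p)\,a^{-2\omega_k}}{(1-q_1)(1-q_2)(1-pa^{-\alpha_k})(1-p^{-1}a^{-\alpha_k})}.$$
Multiply by $\kappa^{-h}\ell$ and put $a^{\alpha_k}=p^{-1}$. This gives
$$\ell N_1\sim\frac{p^{-h/2}a^{-2\omega_k}}{(1-q_1)(1-q_2)(1-p)}.$$
On the other hand, (4) gives
$$\ell Z_1\sim\frac{(-p)^{2-h}a^{-\Gamma}}{(1-q_1)(1-q_2)(1-p)}.$$
By Lemma 6.2, $a^{-\Gamma}=p^{(h-4)/2}a^{-2\omega_k}$ on $D$. Since $h$ is even, the two leading terms agree. So $g=0$ for $d=1$ as well.

By $W$-invariance, $\mathcal D$ now has no poles, and so $\mathcal D\in\mathbb C[T]^W$. By (6) and Theorem C, $\mathcal D(at^{2\rho})\to0$ as $t\to0$. Thus every weight $\mu$ of $\mathcal D$ has $(\mu,\rho)>0$. The weights in a $W$-orbit sum to zero, so $\mathcal D=0$. Theorem A is proved. ∎

*Proof of Corollary D.* The series $K_\beta$ is divisible by $z_0^{\beta_0}$, and $z_0=q_2a^{-\theta}$. Setting $z_0=0$ in (8) and using $Z_0=1$ gives $Z_d|_{q_2=0}=1/(q_1;q_1)_d$. Exchange $q_1$ and $q_2$ and apply Theorem A. ∎

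## References

[AFO] H. Awata, H. Fujino, Y. Ohkubo, *Crystallization of deformed Virasoro algebra, Ding–Iohara–Miki algebra and 5D AGT correspondence*, arXiv:1512.08016.

[As] H. Assakaf, *Fundamental fields in the deformed W-algebras*, arXiv:2604.09471.

[AY] H. Awata, Y. Yamada, *Five-dimensional AGT conjecture and the deformed Virasoro algebra*, JHEP 01 (2010) 125.

[BF] A. Braverman, M. Finkelberg, *Semi-infinite Schubert varieties and quantum K-theory of flag manifolds*, J. Amer. Math. Soc. 27 (2014).

[BFG] A. Braverman, M. Finkelberg, D. Gaitsgory, *Uhlenbeck spaces via affine Lie algebras*, Progr. Math. 244 (2006); arXiv:math/0301176.

[BFN1] A. Braverman, M. Finkelberg, H. Nakajima, *Instanton moduli spaces and W-algebras*, Astérisque 385 (2016).

[BFN2] A. Braverman, M. Finkelberg, H. Nakajima, *Towards a mathematical definition of Coulomb branches of 3-dimensional N=4 gauge theories, II*, Adv. Theor. Math. Phys. 22 (2018).

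[BFN3] A. Braverman, M. Finkelberg, H. Nakajima, *Coulomb branches of 3d N=4 quiver gauge theories and slices in the affine Grassmannian*, Adv. Theor. Math. Phys. 23 (2019).

[BP1] P. Bouwknegt, K. Pilch, *The deformed Virasoro algebra at roots of unity*, Comm. Math. Phys. 196 (1998).

[BP2] P. Bouwknegt, K. Pilch, *On deformed W-algebras and quantum affine algebras*, arXiv:math/9801112.

[CFHM] S. Cremonesi, G. Ferlito, A. Hanany, N. Mekareeya, *Coulomb branch and the moduli space of instantons*, JHEP 12 (2014) 103.

[FFJMM] B. Feigin, E. Feigin, M. Jimbo, T. Miwa, E. Mukhin, *Fermionic formulas for eigenfunctions of the difference Toda Hamiltonian*, Lett. Math. Phys. 88 (2009).

[FL] V. Fateev, A. Litvinov, *On AGT conjecture*, JHEP 02 (2010) 014.

[FOS] M. Fukuda, Y. Ohkubo, J. Shiraishi, *Generalized Macdonald functions on Fock tensor spaces and duality formula for changing preferred direction*, Comm. Math. Phys. 380 (2020).

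[FR] E. Frenkel, N. Reshetikhin, *Deformations of W-algebras associated to simple Lie algebras*, Comm. Math. Phys. 197 (1998).

[KP] T. Kimura, V. Pestun, *Quiver W-algebras*, Lett. Math. Phys. 108 (2018).

[KS] C. Keller, J. Song, *Counting exceptional instantons*, arXiv:1205.4722.

[MO] D. Maulik, A. Okounkov, *Quantum groups and quantum cohomology*, Astérisque 408 (2019).

[MW] D. Muthiah, A. Weekes, *Coulomb branches, quantized zastavas, Kac polynomials, and shuffle algebras*, arXiv:2607.24711.

[Na] H. Nakajima, *Quiver varieties and t-analogs of q-characters of quantum affine algebras*, Ann. of Math. 160 (2004).

[Ne] N. Nekrasov, *BPS/CFT correspondence: non-perturbative Dyson–Schwinger equations and qq-characters*, JHEP 03 (2016) 181.

[Ng] A. Neguț, *The q-AGT-W relations via shuffle algebras*, Comm. Math. Phys. 358 (2018).

[SB] E. Sysoeva, A. Bykov, *Recurrence relation for instanton partition function in SU(N) gauge theory*, arXiv:2209.14949.

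[SKAO] J. Shiraishi, H. Kubo, H. Awata, S. Odake, *A quantum deformation of the Virasoro algebra and the Macdonald symmetric functions*, Lett. Math. Phys. 38 (1996).

[SV] O. Schiffmann, E. Vasserot, *Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on A²*, Publ. Math. IHÉS 118 (2013).

[T] M. Taki, *On AGT-W conjecture and q-deformed W-algebra*, arXiv:1403.7016.

[Y] S. Yanagida, *Five-dimensional SU(2) AGT conjecture and recursive formula of deformed Gaiotto state*, arXiv:1005.0216; *Norm of the Whittaker vector of the deformed Virasoro algebra*, arXiv:1411.0462.
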